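\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}\newcommand{\spp}{\mathfrak{sp}}
\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\ad}{{\rm ad}\,}\newcommand{\Ad}{{\rm Ad}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\pf}[1]{\par\medskip\noindent{\it #1}}
\newcommand{\qed}{\hfill q.e.d.\par\medskip}
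\begin{document}

\title{{\bf Hyperpolar actions in nonnegative curvature\\
that do not come from symmetric spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Equifocal submanifolds of higher codimension in irreducible compact symmetric
spaces are orbits of Hermann actions. Fang, Grove and Thorbergsson conjectured
that, more generally, every irreducible polar action on a compact simply
connected manifold of nonnegative curvature is a quotient of a polar action on
a symmetric space. We disprove this conjecture by an infinite family of
hyperpolar actions of type $\widetilde C_2$. We then determine, with no
curvature assumption, exactly which polar actions of this type are such
quotients. The exceptions are recognized by their slice representations. They
form one infinite series and five sporadic cases, and all of these occur.
\end{abstract}

\section{Introduction}
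Let a compact connected Lie group $G$ act isometrically on a compact
Riemannian manifold $M$. The action is {\it polar} if some complete connected
immersed submanifold, called a {\it section}, meets every orbit and is
orthogonal to the orbits wherever it meets them. It is {\it hyperpolar} if the
sections are flat. The basic examples are the Hermann actions, that is, the
actions of symmetric subgroups on symmetric spaces of compact type. Their
principal orbits are equifocal in the sense of Terng-Thorbergsson [TT]. By
lifting to a Hilbert space, Koike proved the following.

\head{Fact 1 ([Koi]).} {\sl The mean curvature flow of a non-minimal equifocal
submanifold of a symmetric space of compact type follows the gradient of an
explicit convex function on a Euclidean chamber, and reaches a focal
submanifold in finite time.}

\medskip
Results of this kind hold in much more general ambient spaces ([AR], [LR]). So
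one wants to know how far the supply of examples extends beyond Hermann
actions. Two rigidity theorems suggest that it does not extend far.

\head{Fact 2 ([Chr], [Kol1]).} {\sl An equifocal submanifold of codimension at
least two in an irreducible simply connected symmetric space of compact type
is a principal orbit of a Hermann action.}

\head{Fact 3 ([FGT]).} {\sl A polar action of cohomogeneity at least two on a
compact simply connected manifold of positive curvature is equivariantly
diffeomorphic to a polar action on a rank one symmetric space.}

\medskip
We say that an action {\it comes from a symmetric space} if $M$ is
equivariantly diffeomorphic to $S/L$, where a compact connected group
$\widehat G$ acts polarly on a compact symmetric space $S$, a closed normal
subgroup $L$ acts freely, and $G=\widehat G/L$. The following was proposed in
[FGT] and again in [FG].

\head{Conjecture.} {\sl An irreducible polar action on a compact simply
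connected manifold of nonnegative sectional curvature comes from a symmetric
space.}

\medskip
These papers leave the precise meaning of ``irreducible'' open, but they name
the actions to be excluded: those whose orbit space splits, those whose
mirrors all meet, and those which are not {\it primitive} (the isotropy groups
along a chamber do not generate $G$). The actions below are of none of these
kinds. Their orbit space is the triangle with angles
$\frac\pi4,\frac\pi4,\frac\pi2$, as for the isotropy action of a Grassmannian
of rank two. We say that a polar action with such an orbit space has
{\it type $\widetilde C_2$}.

For $a,b\geq2$, let $G=Sp(a)\times Sp(b)\times Sp(2)$ act by
$(g,g',h)(A,B)=(gAh^{-1},g'Bh^{-1})$ on
$$M_{a,b}:=\{(A,B)\in\HH^{a\times2}\oplus\HH^{b\times2}\ \vert\
|A|^2+|B|^2=1,\ A^*A-B^*B\in\R\cdot1_2\}.$$

\head{Theorem A.} {\sl The conjecture is false. More precisely, the following
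hold for all $a,b\geq2$.

{\rm(i)} $M_{a,b}$ is a compact simply connected manifold. It has a
$G$-invariant metric of nonnegative sectional curvature for which the action
is hyperpolar, primitive and of type $\widetilde C_2$.

{\rm(ii)} This action does not come from a symmetric space.}

\medskip
The mean curvature flow does not detect these examples. For the metric induced
by the sphere, the orbits in $M_{a,b}$ move by one of the vector fields which
Koike computed for Hermann actions (see Section 4).

Next we find all the ways in which an action of type $\widetilde C_2$ can fail
to come from a symmetric space. Number the sides of the triangle by $0,1,2$,
side $1$ being the hypotenuse. The {\it multiplicity} $m_i$ is the drop in the
dimension of the orbits over side $i$. The slice representation at the right
angle has two irreducible summands. We call the action {\it exotic} if, after
possibly exchanging the sides $0$ and $2$, one of the following holds:

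\smallskip
(a) a simple ideal of the isotropy algebra at the right angle acts
nontrivially on both summands;

(b) $(m_0,m_1,m_2)=(1,5,4)$;

(c) $(m_0,m_1,m_2)=(1,1,5)$, and the isotropy algebra at the right angle acts
on $\C\oplus\C^3$ as $\R\oplus\su(3)$, where $\R$ has weights $(3,c)$ with
$c=2$ or $c=3$.

\head{Theorem B.} {\sl Let $G$ act polarly, with type $\widetilde C_2$, on a
compact simply connected manifold $M$.

{\rm(i)} If the action is not exotic, then it comes from a symmetric space. In
fact $M$ is equivariantly diffeomorphic to $(G\times N)/F$, where $K$ acts on
a compact Lie group $N$ by a Hermann action, and the compact group
$F\subset G\times K$ acts freely on $G\times N$ and has the same orbits on $N$
as $K$. In particular $M$ has a hyperpolar metric of nonnegative curvature.

{\rm(ii)} If the action is exotic, then it does not come from a symmetric
space, and its multiplicities appear in Table 1.

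{\rm(iii)} Every row of Table 1 occurs.}

\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
case & $(m_0,m_1,m_2)$ & group of an example (up to covering) & dimension\\
\hline
(a) & $(4b-5,4,4a-5)$ & $Sp(a)\times Sp(b)\times Sp(2)$ & $8(a+b)-6$\\
(a) & $(2,2,3)$ & $Sp(2)\times SU(4)$ & $25$\\
(a) & $(3,2,3)$ & $SU(2)\times SU(3)\times SU(3)$ & $20$\\
(b) & $(1,5,4)$ & $SO(11)$ & $51$\\
(c), $c=2$ & $(1,1,5)$ & $U(1)\times Sp(1)\times SO(7)$ & $24$\\
(c), $c=3$ & $(1,1,5)$ & $U(1)\times Sp(1)\times G_2$ & $17$\\
\hline
\end{tabular}

\smallskip{\bf Table 1.}
\end{center}

\pf{Remark 1.1.} We do not treat other Weyl groups, and we do not list all
manifolds belonging to a given row of Table 1. Whether the five sporadic
examples admit polar metrics of nonnegative curvature remains open.

\pf{Remark 1.2.} The closest earlier work is the study of the spherical type
$C_3$ in [FGT] and [KL], where two exceptional actions on the Cayley plane
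appear. The third and sixth rows of Table 1 were suggested by those actions,
and we follow [KL] in studying the amalgam of the isotropy groups. The manifold
$M_{a,b}$ is a focal manifold of an indefinite Clifford system of
Ferus-Karcher-M\"unzner [FKM]; for nonnegatively curved metrics on some other
such focal manifolds see [QTY]. The proof of Theorem B (i) builds on the link
between Hermann actions and affine Kac-Moody algebras in [HPTT]. Lemma 3.6 is
modelled on Berman's presentation theorem [B] and on the description of
representations of equivariant map algebras by evaluations [NSS]. The spaces
$N$ are expansions in the sense of [Kol2].

\medskip
The last section contains the sporadic examples and the mean curvature flow in
$M_{a,b}$.

\section{Preliminaries}
Let $G$ act polarly, with type $\widetilde C_2$, on a compact simply connected
manifold $M$. Fix an invariant inner product on its Lie algebra $\fg$.

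\head{2.1. The chamber and its isotropy groups}
There are no exceptional orbits. The closure $C$ of a component of the regular
set in the universal cover of a section is mapped isometrically onto $M/G$
([AT], [GZ]). For $J\subsetneq\{0,1,2\}$, the isotropy group $H_J$ is constant
along the open face of $C$ which lies on exactly the sides in $J$. Let
$\fh_J$ be its Lie algebra, and put $H=H_\emptyset$, $\fh=\fh_\emptyset$.

Let $\rho_J$ be the slice representation of $H_J$ on the orthogonal complement
$V_J$ of the fixed vectors. Its orbits are connected, so $H_J=H_J^0H$. Let
$v_i$ be the inward unit normal of side $i$. Then $H_i/H$ is the unit sphere
of $V_i=\R v_i\oplus E_i$, and $\dim E_i=m_i$. We identify $V_i$ with the span
of $H_iv_i$ in $V_{ij}$. In particular $V_{02}=V_0\oplus V_2$, and $H_0,H_2$
are the stabilizers of $v_2,v_0$ in $H_{02}$. For $X\in\fh_i$ and $k\neq i$ we
put
$$D_k(X):={\rm pr}_{E_k}\circ\rho_{ik}(X)\vert_{E_k}\in\so(E_k).$$

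By [GZ, Theorem A] and [Me], the groups $H_J\subset G$ and their slice
representations determine $M$ up to equivariant diffeomorphism. Conversely, let
$H_J\subset G$ be compact subgroups with polar representations, such that the
representation of each $H_{ij}$ has a chamber of the prescribed angle along
which the isotropy groups and slices are the given ones. Then these data belong
to a hyperpolar action of type $\widetilde C_2$ on a compact manifold.

We also need the following fact:
$$H\ \mbox{is generated by the groups}\ H\cap H_i^0\quad(i=0,1,2).
\leqno{(2.1)}$$
Indeed, these generate an open normal subgroup $H'$. The regular part of $M$ is
$G/H\times{\rm int}\,C$, and the strata of codimension two lie over the sides
with $m_i=1$. Since $\pi_1(M)=1$, the corresponding circles $H_i/H$ normally
generate $\pi_1(G/H)$. They lift to closed curves in $G/H'$, so $H'=H$.

\head{2.2. The slice representations at the acute vertices}
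Let $J=\{i,j\}$ be $01$ or $12$. By [D] and [EH], the skew endomorphisms of
$V_J$ tangent to the orbits form a Lie algebra $\fk_J$, and
$\fs_J=\fk_J\oplus V_J$ is the Cartan decomposition of a noncompact simple Lie
algebra of real rank two. The bracket on $V_J$ may be rescaled by a positive
factor. Table 2 lists all possibilities ([EH]; see also the tables in [GWZ]).
We call $\rho_i(\fh_i)$ the {\it face algebra} of side $i$. A summand in
square brackets is optional.

\begin{center}{\small
\begin{tabular}{|l|c|c|c|c|c|}
\hline
& $\rho_J(\fh_J)$ & $V_J$ & multiplicities & face algebras & $\fm_J$\\
\hline
R & $\R+\so(k+2)$ & $\R^2\otimes\R^{k+2}$ & $1,\ k\geq1$ &
$\so(2),\ \so(k+1)$ & $\so(k)$\\
R$'$ & $\R+\fg_2$ & $\R^2\otimes\R^7$ & $1,\ 5$ & $\so(2),\ \su(3)$ &
$\so(5)$\\
R$''$ & $\R+\mathfrak{spin}(7)$ & $\R^2\otimes\R^8$ & $1,\ 6$ &
$\so(2),\ \fg_2$ & $\so(6)$\\
C & $\su(2)+\su(k+2)\,[+\R]$ & $\C^2\otimes\C^{k+2}$ & $2,\ 2k+1\geq3$ &
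$\so(3),\ \fu(k+1)$ & $\R^2+\su(k)$\\
H & $\spp(2)+\spp(k+2)$ & $\HH^{(k+2)\times2}$ & $4,\ 4k+3\geq3$ &
$\so(5),\ \spp(k+1)+\spp(1)$ & $\spp(1)^2+\spp(k)$\\
D & $\so(5)$ & $\so(5)$ & $2,\ 2$ & $\so(3),\ \so(3)$ & $\R^2$\\
U & $\su(5)\,[+\R]$ & $\Lambda^2\C^5$ & $4,\ 5$ & $\so(5),\ \su(3)\,[+\R]$ &
$\R+\su(2)^2$\\
S & $\so(10)\,[+\R]$ & $\C^{16}$ & $6,\ 9$ & $\so(7),\ \su(5)\,[+\R]$ &
$\R+\su(4)$\\
\hline
\end{tabular}}

\smallskip{\bf Table 2.}
\end{center}

The tangent plane of the section is maximal abelian in $V_J$, and $\fm_J$ is
its centralizer in $\fk_J$. We have $\rho_J(\fh_J)+\fm_J=\fk_J$ and
$\rho_J^{-1}(\fm_J)=\fh$. The chamber determines simple restricted roots
$\alpha_i,\alpha_j$. Their root spaces generate the sum $\fn_J$ of the positive
root spaces.

The space $V_i$ generates a simple subalgebra $\fs_i=\fk_i\oplus V_i$ of rank
one, with subalgebras $\fm_i$ and $\fn_i$. In the first three rows
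$\fk_i=\so(V_i)$. In the others $\fk_i$ is the normalizer of the face algebra
in $\so(V_i)$. We have $\fm_J=\fm_i+\fm_j$. Each $\fm_i$ is an ideal of $\fm_J$
whose complementary ideal centralizes $\fs_i$. Thus restriction to
$E_i\oplus E_j$ embeds $\fm_J$ in $\fm_i\oplus\fm_j$.

For every $J'$ let $\fd_{J'}$ be the sum of the simple ideals of $\fh_{J'}$
which act nontrivially on $V_{J'}$. The table gives the following.

\smallskip
(S1) $\fd_i\subset\fd_J$, $\rho_J(\fd_i)\subset\fk_i$ and
$\fd_J\cap\fh=\fd_i\cap\fh+\fd_j\cap\fh$. If $m_i,m_j\geq2$, then
$\fh_J=\fd_J+\fh$. If $m_i=1<m_j$, then $\fh_J=\fd_J+\fh_i\neq\fd_J+\fh$.

(S2) The centre of $\fm_J$ is mapped onto the centre of $\fm_i\oplus\fm_j$, and
$\fm_i\cap\fm_j$ is semisimple. (Compare the dimensions of the centres.)

(S3) In the last five rows, $[\fm_i,\fm_i]\subset\rho_J(\fd_i\cap\fh)$.

\smallskip
For row R$'$ write $\R^7={\rm Im}\,\HH\oplus\HH$, so that $G_2$ contains the
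group $SO(4)$ of the maps $(u,v)\mapsto(qu\bar q,pv\bar q)$ with
$p,q\in Sp(1)$. Let $R_u$ denote right multiplication by $u$. The stabilizer of
${\bf i}$ in $G_2$ is $SU(3)$, and its complex structure equals
$\pm R_{\bf i}$ on $\HH$. The section is spanned by $f_1\otimes{\bf i}$ and
$f_2\otimes{\bf j}$, where $f_1,f_2$ is the standard basis of $\R^2$. If
$m_i=1$ and $m_j=5$, then $E_j=f_2\otimes(\R{\bf k}\oplus\HH)$. An element
$X\in\fh_i$ which centralizes $\fh$ and rotates $V_i$ with speed $2$ rotates
$\R^2$ with speed $1$, and generates the maps with $p=1$,
$q=e^{\pm t{\bf k}/2}$ on $\R^7$. Hence:

\smallskip
(S4) $D_j(X)=\pm\frac12R_{\bf k}$ on $\HH\subset E_j$. The weights of $X$ on
$\R^2\otimes\HH$ and on $\fg_2\ominus\so(4)$ are $\pm\frac12,\pm\frac32$.

\head{2.3. The lift to a Hilbert space}
Let $S=U/U'$ be a compact symmetric space with $U$ compact and connected, and
let $\widehat G\subset U$ act with a flat section $\exp(\fa)U'$. The group
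$\mathcal G$ of $H^1$-paths $g$ in $U$ with
$(g(0),g(1))\in\widehat G\times U'$ acts on $V=H^0([0,1],\fu)$ by gauge
transformations, which are affine isometries. Parallel transport gives a
Riemannian submersion $V\to S$. It is the quotient by the free action of the
normal subgroup $\{g(0)=e\}$, and the space $\fa$ of constant paths is a
section for $\mathcal G$ ([T], [TT]). So $\mathcal G$ and $\widehat G$ have the
same orbit space, isotropy groups and slice representations.

\section{Proofs of Theorems A and B}
We first study the exotic actions.

\head{Lemma 3.1.} {\sl In case {\rm(a)} one of the following holds, after
possibly exchanging $0$ and $2$.

{\rm(i)} The multiplicities are $(2,2,3)$ or $(3,2,3)$, the face algebra of
side $2$ is $\fu(2)$, and $\fh_{02}$ acts on $V_2$ as $\so(4)$.

{\rm(ii)} The multiplicities are $(4k+3,4,4l+3)$, and $\fh_{02}$ acts on
$\HH^{k+1}\oplus\HH^{l+1}$ as $\spp(k+1)\oplus\spp(l+1)\oplus\spp(1)$, the last
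ideal acting on both summands.}

\pf{Proof.} For $i=0,2$ let $A_i\supset B_i$ be the images of $\fh_{02}$ and
$\fh_i$ in $\so(V_i)$. By Table 2, $B_i$ is one of $\so(n)$, $\fu(n)$,
$\su(3)$, $\su(5)$, $\spp(n)\oplus\spp(1)$, $\fg_2$ in its standard
representation. By the list of transitive actions on spheres, either
$A_i=\so(V_i)$ or $[A_i,A_i]\subset B_i$. Let $\fq$ be a simple ideal of
$\fh_{02}$ acting on both summands. Call it {\it large on} $V_i$ if the
stabilizer of $v_i$ does not project onto $\fq$. It is large on $V_i$ unless
$A_i=\spp(n)\oplus\spp(1)$ with $n\geq1$ and $\fq$ is a factor $\spp(1)$.

Suppose that some such $\fq$ is large, say on $V_0$. The stabilizer of $v_0$ is
$\fh_2$, so $B_2$ does not contain $\fq$. Hence $A_2=\so(n)\neq B_2$, where
$n=\dim V_2$ is $4$ or at least $6$. If $n\geq6$, then $\fq=A_2$ is large on
$V_2$ too. Then $A_0=\so(V_0)=\fq$ and $B_2\cong\so(n-1)$, which is not on our
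list. So $n=4$ and $B_2=\fu(2)$, whence $m_1=2$. As $\fq\cong\su(2)$ is large
on $V_0$, we have $m_0=2$ or $3$. This is (i).

Otherwise $A_i=\spp(n_i)\oplus\spp(1)$ for $i=0,2$. If two simple ideals acted
on both summands, then $\fh_{02}$ would act on $S^3\times S^3$ through a
six-dimensional algebra and $B_0$ would be $\su(2)$, which is not on the list.
So $\fh_{02}$ acts as in (ii), and $B_i=A_i$. By Table 2, either $m_1=4$ or the
multiplicities are $(3,1,3)$.

In the latter case $\fd_{02}=\fq\oplus\fq_0\oplus\fq_2$, where
$\fq_i\cong\spp(1)$ acts only on $V_i$. The two ideals of $\fd_0\cong\so(4)$
are $\fq_0$ and a diagonal of $\fq\oplus\fq_2$. They are conjugate in
$\fd_{01}\cong\so(5)$. Let $\lambda(\cdot)>0$ denote the ratio of the inner
product of $\fg$ to the negative Killing form of a simple subalgebra. Then
$\lambda(\fq_0)=\lambda(\fq)+\lambda(\fq_2)$, and in the same way
$\lambda(\fq_2)=\lambda(\fq)+\lambda(\fq_0)$. This is impossible.\qed

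Suppose that $m_0=m_1=1$. Then $\fh=\ker\rho_{01}$, and its orthogonal
complement in $\fh_{01}$ is $\R Z\oplus\so(3)$. Choose nonzero $X_i\in\fh_i$
orthogonal to $\fh$, with $X_1$ rotating $V_1$ with speed $2$. After scaling
$X_0$ and $Z$, the representation $\R^2\otimes\R^3$ leaves two possibilities:
$$(X_0,X_1)=(y,\,Z+x),\leqno{(3.1)}$$
$$(X_0,X_1)=(Z+x,\,2y).\leqno{(3.2)}$$
Here $x,y\in\so(3)$ generate unit speed rotations about orthogonal axes. The
element $X_0$ rotates $V_0$ with speed $1$ in (3.1) and with speed $2$ in
(3.2).

Suppose in addition that the vertex $12$ belongs to row R$'$. Since
$\dim V_0=2$, $X_0$ normalizes $\fd_2=\su(3)$. It also centralizes $\fh$ and
fixes $v_2$. So it acts on $V_2=\C\oplus\HH$ as
$0\oplus(\pm\frac c2R_{\bf i})$ for some real $c\geq0$. In (3.1) the centre of
$\rho_{02}(\fh_{02})$ then has weights $(3,c)$, as in the definition of (c).

\head{Lemma 3.2.} {\sl In this situation, let $e$ be a unit vector in a unitary
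representation of $H_{01}$. Assume that $e$ has weight $\frac c2$ for $X_0$,
and is a sum of vectors of weights $\pm\frac12,\pm\frac32$ for $X_1$. Then
{\rm(3.1)} holds and $c\in\{0,1,2,3\}$. If $c\geq2$, then
$|X_1e|^2=\frac34$.}

\pf{Proof.} The weights of $2y$ are integers, so (3.2) is impossible. By
projecting $e$, we may assume that $Z$ acts with a weight $\zeta$ and that $e$
lies in an irreducible $\so(3)$-module of spin $s$. Then
$s\in\frac c2+\Z_{\geq0}$, so $c$ is an integer. In the model of binary forms,
the vectors of $x$-weight $\pm s$ are $(\xi\pm\eta)^{2s}$, while the monomials
in $\xi,\eta$ are the weight vectors of $y$. Hence $e$ has nonzero components
of $x$-weights $s$ and $-s$. Thus $\zeta\pm s\in\{\pm\frac12,\pm\frac32\}$,
and $c\leq3$. If $c=2$ then $(\zeta,s)=(\pm\frac12,1)$, and if $c=3$ then
$(\zeta,s)=(0,\frac32)$. In both cases
$|X_1e|^2=\zeta^2+\frac12\left(s(s+1)-\frac{c^2}4\right)=\frac34$.\qed

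By (S4), such a vector $e$ exists in
$(\su(3)\ominus\fu(2))^\C\subset\fg^\C$. So for row R$'$ we always have (3.1)
and $c\in\{0,1,2,3\}$.

\head{Lemma 3.3.} {\sl No polar action on a compact symmetric space has the
same orbit space and slice representations as an exotic action. In particular,
an exotic action does not come from a symmetric space.}

\pf{Proof.} Suppose that there is such an action. Its sections are totally
geodesic, hence nonnegatively curved, and the angles of the orbit space add up
to $\pi$. By the Gauss-Bonnet theorem the sections are flat. We pass to the
action of $\mathcal G$ on $V$ from 2.3 and use the notation of Section 2 for
it. All the $V_J$ are now subspaces of $V$, and $\fh_J$ acts on them by the
linear parts of Killing fields.

For a singular line $\ell$ in the section $\fa$, let $E_\ell$ be the span of
the values on $\fa$ of the Killing fields of $\mathcal G$ which vanish along
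$\ell$. These fields are affine. So the shape operators of a principal orbit
through a point of $\fa$ act on $E_\ell$ by a principal curvature with focal
line $\ell$. Therefore distinct lines give orthogonal spaces. The space
$V_{12}$ is the sum of $\fa$ and the $E_\ell$ for the lines through the vertex
$12$. Hence $E_0\perp V_{12}$.

Let $X\in\fh_0$, and let $D$ be the compression of its linear part to
$V_{12}$. Every section of $\rho_{12}$, translated to the vertex, is a section
for $\mathcal G$, and the Killing field $X$ is orthogonal to it. So $D$ is
tangent to the orbits of $\rho_{12}$, that is, $D\in\fk_{12}$. Since $X$ maps
$\fa$ into $E_0$, we have $D\in\fm_{12}$. Thus
$$(D_1(X),D_2(X))\in\fm_{12}\qquad\mbox{for all }X\in\fh_0.\leqno{(3.3)}$$

In case (i) of Lemma 3.1 we have $D_2(\fh_0)=\so(3)$, while $\fm_{12}$ is
abelian. This contradicts (3.3).

In case (ii) we have $\rho_{01}(\fd_0)=\fk_0$. The orthogonal complement of
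$\fm_0$ in $\fk_0$ generates $\fk_0$. It maps $E_1$ into other root spaces, so
$D_1$ vanishes on it. Also $D_2$ is a homomorphism on $\fh_0$. By (3.3),
$D_2(\fd_0)$ lies in the kernel $\spp(l)$ of $\fm_{12}\to\so(E_1)$. So it acts
trivially on the summand ${\rm Im}\,\HH$ of $E_2={\rm Im}\,\HH\oplus\HH^l$. But
$\fd_0$ contains the diagonal $\spp(1)$ of $\spp(l+1)\oplus\spp(1)$ which
fixes $v_2$, and this acts on ${\rm Im}\,\HH$ by the adjoint representation.

In case (b) the vertices $01$ and $12$ have the same face algebra on side $1$.
So they belong to the rows R$'$ and U, and this face algebra is $\su(3)$. The
algebra $\fm_{12}$ commutes with the complex structure of $V_1$, which is
$\pm R_{\bf i}$ on $\HH\subset E_1$. This contradicts (3.3) and (S4).

In case (c) let $e=f_2\otimes w$, with $w\in\HH\otimes\C$, be a unit vector of
weight $\frac c2$ for $X_0$ in $E_2^\C\subset V^\C$. By (S4), Lemma 3.2
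applies and gives $|X_1e|^2=\frac34$. But
$X_1e=\pm f_1\otimes w\pm\frac12f_2\otimes R_{\bf k}w$ has squared length
$\frac54$.

The last assertion follows because division by a freely acting normal subgroup
changes neither the orbit space nor the slice representations.\qed

\pf{Proof of Theorem A.} Let $\gamma_0,\dots,\gamma_4$ be a basis of the
traceless Hermitian quaternionic $2\times2$ matrices with
$\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}$. Put
$P_i(A,B)=(A\gamma_i,-B\gamma_i)$. These maps are symmetric,
$P_iP_j+P_jP_i=2\delta_{ij}$, and
$$M:=M_{a,b}=\{p\ \vert\ |p|=1,\ \langle P_ip,p\rangle=0\ \ (0\leq i\leq4)\}.$$
On $M$ the vectors $p,P_0p,\dots,P_4p$ are orthonormal. So $M$ is a compact
submanifold and they frame its normal bundle in the Euclidean space. The
products $P_iP_j$ $(i<j)$ span the Lie algebra of the factor $Sp(2)$.

On $M$ the matrices $A^*A$ and $B^*B$ are simultaneously diagonalizable. Hence
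each orbit contains exactly one point
$$A=\tfrac1{\sqrt2}\,{\rm diag}(\cos\theta_1,\cos\theta_2),\quad
B=\tfrac1{\sqrt2}\,{\rm diag}(\sin\theta_2,\sin\theta_1),\qquad
0\leq\theta_1\leq\theta_2\leq\tfrac\pi2.\leqno{(3.4)}$$
Real diagonal matrices are orthogonal to the orbits. So (3.4), with
unrestricted $\theta_i$, is a flat section, and the action has type
$\widetilde C_2$. The principal isotropy group
$Sp(a-2)\times Sp(b-2)\times Sp(1)^2$ is connected, and the singular set has
codimension greater than two. Thus $M$ is simply connected. The isotropy groups
at the vertices $A=0$ and $B=0$ contain $Sp(a)$ and $Sp(b)$ respectively, and
project onto $Sp(2)$. Thus the action is primitive.

At the right angle $(\theta_1,\theta_2)=(0,\frac\pi2)$ the second columns of
$A$ and $B$ both vanish. The normal space there is $\HH^{a-1}\oplus\HH^{b-1}$,
formed by the entries of the second columns below the first row. The normal
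subgroup $\{{\rm diag}(1,q)\}\subset Sp(2)$ of the isotropy group acts on both
summands. So the action is exotic, and (ii) follows from Lemma 3.3.

It remains to find the metric. Let $X,Y\in T_pM$. After an orthogonal change of
the $P_i$, we may assume that $\langle P_iX,X\rangle=\langle P_iX,Y\rangle=0$
for $i\geq2$. By the Gauss equation, the unnormalized curvature of the induced
metric is
$$\kappa(X,Y)=|X\wedge Y|^2+\sum_{i=0}^1\left(\langle P_iX,X\rangle
\langle P_iY,Y\rangle-\langle P_iX,Y\rangle^2\right).$$
Use coordinates in which $P_0(u,v)=(u,-v)$ and $P_1(u,v)=(v,u)$. Write
$X=(u,v)$, $Y=(u',v')$, $\zeta=P_0P_1$ and
$\omega=\langle\zeta X,Y\rangle=\langle v,u'\rangle-\langle u,v'\rangle$. Then
$$\begin{array}{rl}
\kappa(X,Y)+\omega^2&=2|u\wedge u'|^2+2|v\wedge v'|^2
+4\langle u,v\rangle\langle u',v'\rangle
-4\langle u,v'\rangle\langle v,u'\rangle\\[2pt]
&=2|u\wedge u'+v\wedge v'|^2\ \geq\ 0.
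\end{array}\leqno{(3.5)}$$

Give $Sp(2)$ the bi-invariant metric with $|P_iP_j|^2=\frac12$ for $i\neq j$.
Give $M=(M\times Sp(2))/Sp(2)$ the quotient metric, where
$g(p,h)=(gp,hg^{-1})$. This is a Cheeger deformation [Che]. It is $G$-invariant
and changes the metric only along the $Sp(2)$-orbits. So (3.4) is still a flat
section.

Let $\widetilde X=(X,\xi)$ and $\widetilde Y=(Y,\eta)$ be horizontal at
$(p,e)$. Choose $\zeta$ as above and put
$\mu=\frac12\langle\zeta,[\xi,\eta]\rangle$. The curvature of the second factor
is $\frac14|[\xi,\eta]|^2\geq2\mu^2$. The vertical Killing field
$\zeta^*=(\zeta p,-\zeta)$, whose second component is left invariant, satisfies
$|\zeta^*|^2=\frac32$ and
$\langle\nabla_{\widetilde X}\zeta^*,\widetilde Y\rangle=\omega+\mu$. So
O'Neill's term is at least $3(\omega+\mu)^2/|\zeta^*|^2$. By (3.5), the
curvature of the quotient is at least
$$-\omega^2+2\mu^2+2(\omega+\mu)^2=(\omega+2\mu)^2\geq0.$$
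This proves (i).\qed

For the rest of this section we assume that the action is not exotic. We first
glue the algebras $\fs_J$ together.

Since (b) fails, Table 2 shows that the two vertices on side $1$ give the same
$\fk_1\subset\so(V_1)$. We scale the bracket of $\fs_{12}$ so that they give
the same $\fs_1$. Put $\fs_{02}=\fs_0\oplus\fs_2$. Since (a) fails,
$\fd_{02}=\fd_0\oplus\fd_2$, with $\fd_i$ acting only on $V_i$. So the image of
$\fh_{02}$ in $\so(V_i)$ normalizes the face algebra. Hence
$\rho_{02}(\fh_{02})\subset\fk_{02}$, and (S1) holds for $J=02$ also. Put
$$\widehat\fm:=\{(D_0,D_1,D_2)\in\fm_0\oplus\fm_1\oplus\fm_2\ \vert\
(D_0,D_1)\in\fm_{01},\ (D_1,D_2)\in\fm_{12}\}.$$
This compact Lie algebra acts by derivations on all the $\fs_J$, compatibly
with the inclusions.

Let $\fm_i$ act on $E_k$ through $\fs_{ik}$. We claim that this maps $\fm_i$
into $\widehat\fm$. For $i=1$ this is clear. For $i=0$ we need
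$(D\vert_{E_1},0)\in\fm_{12}$ for all $D\in\fm_0$. This is trivial if $m_0=1$
or $m_1=1$. Otherwise it follows from (S3) for $D\in[\fm_0,\fm_0]$, because
$\fd_0\cap\fh$ acts on $V_{12}$ and acts trivially on $E_2$. It follows from
(S2) for central $D$. The case $i=2$ is symmetric.

The maps $\fm_i\to\widehat\fm$ are injective and $\widehat\fm$-equivariant, so
their images are ideals. Two of them agree on
$\fm_i\cap\fm_j\subset\fs_{ij}$. Indeed, their difference is equivariant, and
its values act trivially on $\fs_{ij}$ and so centralize $\fm_i$; it therefore
vanishes on the semisimple algebra $\fm_i\cap\fm_j$. Thus every $\fm_J$ is an
ideal of $\widehat\fm$. Put $\fm=\sum\fm_i\subset\widehat\fm$.

Let $\cL$ be the amalgam (colimit) of the $\fs_J$, divided by its centre. It
inherits a grading $\cL=\bigoplus\cL_\beta$ by $\sum\Z\alpha_i$, an action of
$\widehat\fm$, and an involution $\theta$ which is the Cartan involution on
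each $\fs_J$. Let $\cK$ be the fixed algebra of $\theta$, and let $\vartheta$
be the antilinear extension of $\theta$ to $\cL^\C$. Let $\fn$ be the
subalgebra generated by the $\fn_i$, and put $\fa=\sum\R v_i$ and
$\cK_J=\fk_J+\fm$.

\head{Lemma 3.4.} {\sl {\rm(i)} The $\fs_J$ embed in $\cL$,
$\cL=\theta\fn\oplus\fm\oplus\fa\oplus\fn$, and $\fn$ is the amalgam of the
$\fn_J$.

{\rm(ii)} $\cL^\C$ is a twisted loop algebra of a simple Lie algebra, or a sum
of two of these. In the second case all $m_i$ equal $2$.

{\rm(iii)} $\cL^\C$ is a Lie algebra over $\C[z^{\pm1}]$, free of finite rank,
where $\C[z^{\pm1}]$ acts on each summand as its centroid. The operator $z$ is
homogeneous of a degree $\delta$ with positive coefficients, and
$\theta z\theta=\vartheta z\vartheta=z^{-1}$. All fibres are semisimple, and
$\vartheta$ defines a compact form $\fu$ of the fibre at $z=1$.}

\pf{Proof.} Choose a maximal torus and a positive system in $\widehat\fm$.
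Together with $\fn_J$ they determine compatible Cartan and Borel subalgebras of
all the $\fs_J^\C$. The simple root vectors of $\fs_J^\C$ are those of
$\fm_J^\C$, together with the lowest weight vectors of $\fm_i^\C$ in the
complexified root spaces of the $\alpha_i$, $i\in J$. So the set $B_J$ of
simple root lines of $\fs_J^\C$ is the union of the $B_i$, $i\in J$.

Let $B=B_0\cup B_1\cup B_2$, where lines of degree zero are identified if they
coincide in $\widehat\fm^\C$. Choose $\mathfrak{sl}_2$-triples
$e_b,\ f_b=-\vartheta e_b,\ h_b$ for $b\in B$. Any two elements $b,b'$ lie in a
common $B_J$, which defines a Cartan integer. It does not depend on $J$: if $b$
or $b'$ has degree zero, it can be computed from the action of $\widehat\fm$,
and otherwise $b,b'$ lie in a smallest $B_J$. We obtain a generalized Cartan
matrix $A$. By Serre's theorem for each $\fs_J^\C$, the complexified amalgam is
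presented by the Chevalley-Serre relations of $A$.

The Cartan matrix of $\alpha_0,\alpha_1,\alpha_2$ has Coxeter type
$\widetilde C_2$. So some combination $\sum c_iv_i$ with all $c_i>0$ is
central. Each $v_i$ is dominant in $\fs_i^\C$ and nonzero in every simple
factor, so it is a positive combination of all the $h_b$, $b\in B_i$. Hence the
transpose of $A$ has a strictly positive null vector. By [Ka, Corollary 4.3],
every component of $A$ is affine. Complex conjugation permutes the components,
and it does so transitively because $\fs_{01}$ and $\fs_{12}$ are simple and
overlap. If there are two components, then each $\fs_i^\C$ meets both, so
$\fs_i=\mathfrak{sl}(2,\C)$ and $m_i=2$. Now (ii) follows from [Ka, Theorems
9.11, 7.4 and 8.3], as do the first two statements of (i).

In these realizations $\vartheta$ is the standard compact conjugation, and the
loop variable $z$ of each summand satisfies $\vartheta z\vartheta=z^{-1}$. If
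there is one summand, then $\theta z\theta=\epsilon z^{-1}$, as $\theta$
reverses degrees. Here $|\epsilon|=1$, as $\theta$ commutes with $\vartheta$,
and we replace $z$ by $\epsilon^{-1/2}z$. If there are two summands, $\theta$
exchanges them, and we define $z$ on the second as $\theta z^{-1}\theta$. This
gives (iii).

Finally let $\fn'$ be the amalgam of the $\fn_J$, and let $\fm_+$ be the
positive nilpotent part of $\fm^\C$. The $e_b$ generate
$\fm_+\ltimes\fn'^\C$. They satisfy the Serre relations there, since each
relation takes place in some $\fm_+\ltimes\fn_J^\C$. By [Ka, Theorem 9.11]
these relations present $\fm_+\ltimes\fn^\C$. Hence the natural surjection
$\fn'\to\fn$ is injective.\qed

\head{Lemma 3.5.} {\sl There are homomorphisms $\iota:\fh_J\to\cK_J$,
compatible with the inclusions, such that $\iota(X)$ acts on $V_J$ as
$\rho_J(X)$ for $X\in\fh_J$.}

\pf{Proof.} We first define $\iota$ with values in
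$\fk_J+\widehat\fm\subset{\rm Der}\,\cL$. On $\fh$ let $\iota$ be the action on
$E_0\oplus E_1\oplus E_2$. If $m_i=1$, choose a nonzero $X_i\in\fh_i$
orthogonal to $\fh$. It centralizes $\fh$. Let $D(X_i)$ be the triple of the
$D_k(X_i)$, with $i$-th entry zero, and put
$\iota(X_i)=\rho_i(X_i)+D(X_i)$.

We check that $D(X_i)\in\widehat\fm$. This is clear for $i=1$. For $i=0$ we
need $(D_1(X_0),D_2(X_0))\in\fm_{12}$. If the vertex $12$ is in one of the
first three rows, then $\fm_{12}=\so(E_1)\oplus\so(E_2)$. Otherwise
$D_k(X_0)$ is central in $\fm_k$ by (S3), and (S2) applies. The case $i=2$ is
symmetric.

Suppose that some multiplicity in $J$ is greater than one. Put $\iota=\rho_J$
on the ideal $\fd_J$. By (S1) the definitions agree on $\fd_J\cap\fh$, are
compatible with the inclusions, and define $\iota$ on all of $\fh_J$. It is a
homomorphism, since $\iota(X)$ acts on $\fs_J$ as $\rho_J(X)$, and
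$\iota(X_i)$ commutes with $\iota(\fh)$.

There remain the sets $J=\{i,j\}$ with $m_i=m_j=1$. Here $X_i$ and $X_j$
generate the ideal $\fh_J\ominus\fh$. It suffices to extend
$X_i\mapsto D(X_i)$, $X_j\mapsto D(X_j)$ to a homomorphism on this ideal, which
we then add to $\rho_J$. This is trivial if the third multiplicity is also $1$,
so assume that it is not.

{\it Let $J=02$.} Then $X_0$ and $X_2$ commute, and we need that $D_1(X_0)$ and
$D_1(X_2)$ commute. They lie in the centralizer of $\fh$ in $\so(E_1)$. This is
abelian unless both acute vertices belong to row R$'$. In that case let each
$X_i$ rotate $V_i$ with speed $2$. By (S4), $D_1(X_i)=\frac12R_{u_i}$ on
$\HH\subset E_1$ for unit imaginary quaternions $u_i$. The commuting elements
$\exp(\pi X_i)\in H$ act on $\HH$ as $-R_{u_i}$. So $u_0=\pm u_2$, as required.

{\it Let $J=01$}; the case $J=12$ is symmetric. If the vertex $12$ belongs to
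row R$'$, then (3.1) holds and $c\in\{0,1\}$, because (c) fails. For $c=0$ send
$\so(3)$ to zero and $Z$ to $D(X_1)$. For $c=1$ send $Z$ to zero and $x,y$ to
$\pm\frac12R_{\bf k},\pm\frac12R_{\bf i}$.

In the rows R and R$''$, the algebra $\fd_2$ is its own normalizer in
$\so(V_2)$. So $X_0$ acts on $V_2$ like some $T\in\fd_2\cap\fh$. Then $X_0-T$
centralizes $\fd_2$ and is therefore orthogonal to it. As $X_0\perp T$, we get
$T=0$ and $D(X_0)=0$. In case (3.1) we proceed as for $c=0$. In case (3.2) the
element $\exp(\pi X_0)\in H$ acts trivially on $V_2$ and sends $X_1$ to $-X_1$.
So $D(X_1)=0$, and we take the zero homomorphism.

Now $\iota$ is defined, and we must show that its values are inner. For each
$i$ choose $X\in\fh_i$ with $\exp(X)v_i=-v_i$. The derivation $\iota(X)$ is the
sum of an element of $\fk_i$ and an element of $\widehat\fm$ centralizing
$\fs_i$, and it is locally finite. So $\nu_i=(e^{\ad X},e^{\iota(X)})$ is an
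automorphism of $\fg\oplus\cL$. It commutes with $\theta$, preserves $\fh$, and
satisfies $\iota(\nu_iY)=\nu_i\iota(Y)\nu_i^{-1}$ for $Y\in\fh$. It acts on
degrees by the reflection in $\alpha_i$. These reflections generate the affine
Weyl group, and there are finitely many degrees modulo $\Z\delta$. Hence some
product $\nu$ of the $\nu_i$ acts by a translation such that
$$\nu\cL_\beta=\cL_{\beta+k(\beta)\delta},\qquad k(\beta)\in\Z\setminus\{0\}
\quad\mbox{for all degrees }\beta\notin\R\delta.\leqno{(3.6)}$$

On each summand of $\cL^\C$, an element $D\in\widehat\fm$ satisfies
$[D,z]=\chi z$ for a constant $\chi$. If these constants vanish, then $D$ is
$\C[z^{\pm1}]$-linear. It is then inner, because the Killing form over
$\C[z^{\pm1}]$ is nondegenerate in every fibre, and so $D\in\fm$. If there is
one summand, conjugation by $\theta$ gives $\chi=-\chi$. If there are two, then
$\fh_J=\fd_J+\fh$, and we need only consider $D=\iota(Y)$ with $Y\in\fh$. Its
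eigenvalues on $\nu^n\cL_{\alpha_0}$ are those of $\iota(\nu^{-n}Y)$ on
$\cL_{\alpha_0}$. They are bounded in $n$, since $\nu$ acts isometrically on
$\fg$. By (3.6) they are also the eigenvalues of $D$ on $\cL_{\alpha_0}$
shifted by $nk(\alpha_0)\chi$. So $\chi=0$.\qed

Let $\Gamma_J\subset\fg\oplus\cK$ be the graph of $\iota\vert_{\fh_J}$, and let
$\ff$ be the subalgebra generated by these graphs.

\head{Lemma 3.6.} {\sl {\rm(i)} The second projection induces a bijection
$\ff/\Gamma_\emptyset\to\cK/\fm$.

{\rm(ii)} There are numbers $0=t_0<t_1<\cdots<t_r=1$ such that $\ff$ contains
$0\oplus(\cK\cap q\cL^\C)$, where
$q=(z-z^{-1})\prod_{j=1}^{r-1}(z+z^{-1}-2\cos\pi t_j)$.}

\pf{Proof.} (i) Filter $\cK$ by letting $\cK^{(n)}$ be spanned by $\fm$ and the
$v+\theta v$ with $v\in\fn$ of height at most $n$. The positive part
${\rm gr}_+\cK$ of the associated graded algebra is $\fn$. Give $\Gamma_J$ the
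filtration pulled back from $\cK$. Then $\Gamma_J^{(0)}=\Gamma_\emptyset$ and
${\rm gr}_+\Gamma_J=\fn_J$. Filter $\ff$ by
$$\ff^{(0)}=\Gamma_\emptyset,\qquad\ff^{(1)}=\textstyle\sum_i\Gamma_i^{(1)},
\qquad\ff^{(n+1)}=\ff^{(n)}+[\ff^{(1)},\ff^{(n)}]\quad(n\geq1).$$
Since $\fn_J$ is generated in height one, $\Gamma_J^{(n)}\subset\ff^{(n)}$. We
get compatible homomorphisms $\fn_J\to{\rm gr}_+\ff$. By Lemma 3.4 (i) they
extend to a surjection $\fn\to{\rm gr}_+\ff$. Its composition with
${\rm gr}_+\ff\to{\rm gr}_+\cK=\fn$ is the identity. So the latter map is
bijective, which proves (i).

(ii) Let $\ev:\cL^\C\to\fu^\C$ be evaluation at $z=1$. It is injective on each
$\cL_\beta^\C$. By Lemma 3.5, $\nu$ commutes with $z$, so it induces an
automorphism of the compact semisimple algebra $\fu$. Therefore
$z^{-k(\beta)}\nu$ on $\cL_\beta^\C$, and $\nu$ on $\fm^\C$, are diagonalizable
with eigenvalues of modulus one.

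The automorphism $\nu$ preserves $\ff$, and by (i)
$$(\fg\oplus\cK)/\ff\cong(\fg\oplus\fm)/\Gamma_\emptyset.$$
So the minimal polynomial $p$ of $\nu$ on this space has simple roots, all of
modulus one. Thus $p(\nu)\cK$ lies in
$\mathfrak j:=\{Y\in\cK\,\vert\,(0,Y)\in\ff\}$.

Let $\cR$ be the sum of the $\cL_\beta^\C$ with $\beta\notin\R\delta$, and let
$\cR^\pm$ be the eigenspaces of $\theta$ in it. The module $\cR$ has a finite
basis on whose elements $\nu$ acts by factors $\lambda z^k$ with $|\lambda|=1$
and $k\neq0$. Each $p(\lambda z^k)$ has only simple zeros, all on the unit
circle. Choose $q$ as in the statement and divisible by all of them. Then
$q\cR\subset p(\nu)\cR$. Since $\theta q\theta=-q$, we obtain
$q\cR^-\subset p(\nu)\cR^+\subset\mathfrak j^\C$.

The projection of $\ff$ to $\cK$ normalizes $\mathfrak j$, and $\fm$ preserves
$q\cR^-$. By (i) these two span $\cK$, so
$[\cR^+,q\cR^-]\subset\mathfrak j^\C$. Finally $\cR+[\cR,\cR]$ is an ideal
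containing the generators of $\cL^\C$, so it equals $\cL^\C$. Hence
$\cK^\C\cap q\cL^\C=q\cR^-+[\cR^+,q\cR^-]\subset\mathfrak j^\C$.\qed

\pf{Proof of Theorem B.} Statement (ii) follows from Lemmas 3.1 and 3.3, and
(iii) is proved in the next section. We prove (i).

We first construct $N$. Regard a linear form $x$ on $\sum\Z\alpha_i$ as the
derivation which acts on $\cL_\beta$ by $\beta(x)$. The conditions
$\delta(x)=\pi$ and $\alpha_i(x)\geq0$ define a triangle $C_0$ of type
$\widetilde C_2$. Fix an interior point $d$. Every $x$ with $\delta(x)=\pi$ has
the form $d+\ad a$ with $a\in\fa$. If $x$ lies in the open face $J$ of $C_0$,
then $\ker x=\fs_J+\fm+\fa$.

The automorphisms $\theta$ and $e^{2\sqrt{-1}d}\theta$ induce involutions
$\sigma_0$ and $\sigma_1$ of $\fu$. Let $U$ be the simply connected group of
$\fu$, and let $U_0,U_1$ be their fixed groups. Let
$U_0\times U^{r-1}\times U_1$ act on $N:=U^r$ by
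$$(g_0,\dots,g_r)\cdot(u_1,\dots,u_r)
=(g_0u_1g_1^{-1},\dots,g_{r-1}u_rg_r^{-1}).$$
This group is the fixed group of an involution of $N\times N$, so the action is
a Hermann action. Let $K$ be the resulting group of transformations. For
$Y\in\cK$ put $Y(t)=\ev(e^{\sqrt{-1}td}Y)\in\fu$. By the Chinese remainder
theorem, $Y\mapsto(Y(t_0),\dots,Y(t_r))$ maps $\cK$ onto the Lie algebra of
$U_0\times U^{r-1}\times U_1$, with kernel $\cK\cap q\cL^\C$.

Give the $j$-th factor of $N$ the Killing metric divided by $t_j-t_{j-1}$. Then
the product map $N\to U$ is a Riemannian submersion, and it is the quotient by
the free action of $U^{r-1}$. For $x=d+\ad a$ put $\hat a=\ev(\sqrt{-1}a)$ and
$s(x)=(\exp((t_j-t_{j-1})\hat a))_j$. The map $s$ is a horizontal lift of
$x\mapsto\exp\hat a$.

Consider the action of $U_0\times U_1$ on $U$ at $u=\exp\hat a$. Its isotropy
algebra and its normal space are the common $(+1)$- and $(-1)$-eigenspaces of
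$\sigma_0$ and $\Ad(u)\sigma_1\Ad(u)^{-1}$. The second involution is induced by
$e^{2\sqrt{-1}x}\theta$. Moreover $\ev$ maps the sum of the $\cL_\beta^\C$ with
$0\leq\beta(x)<\pi$ bijectively onto $\fu^\C$. So the two eigenspaces are
identified with the $\theta$-even part of $\ker x$ and with $\sqrt{-1}$ times
its $\theta$-odd part. Also, an element $Y\in\cK\cap\ker x$ satisfies
$Y(t)=\Ad(\exp(-t\hat a))Y(0)$, and hence fixes $s(x)$.

It follows that $s$ is a flat section for $K$ with chamber $C_0$. The isotropy
algebra along the face $J$ is $\cK_J$, and the slice is $V_J$. Since $\fm$ acts
faithfully on the sum of the slices, $K$ has Lie algebra
$\cK/(\cK\cap q\cL^\C)$.

Let $F\subset G\times K$ be the connected subgroup whose Lie algebra is the
image of $\ff$. It is generated by the three connected subgroups with Lie
algebras $\Gamma_i$. Each of these is closed. Indeed, the two components of an
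element of its closure act alike on both spaces $V_{ik}$, and $\cK_i$ acts
faithfully on the sum of these spaces; so the Lie algebra of the closure injects
into $\fh_i$. A subgroup of a compact Lie group generated by finitely many
compact connected subgroups is compact. Thus $F$ is compact.

By Lemma 3.6 (i), $F$ has the same orbits on $N$ as $K$. By Lemma 3.6 (i) and
(ii), its isotropy group $F_J$ along the face $J$ has Lie algebra $\Gamma_J$.
So the first projection maps $F_J^0$ onto $H_J^0$, and the slice representation
of $F_J^0$ is the pullback of $\rho_J$. Applying (2.1) to both $M$ and $N$, we
see that $F_\emptyset$ is mapped onto $H$. Hence $F_J=F_J^0F_\emptyset$ is
mapped onto $H_J$. The two representations of $F_J$ on $V_J$ agree, because
$F_\emptyset$ normalizes $F_J^0$ and fixes the $v_i$ in both, and the vectors
$F_J^0v_i$ span $V_J$.

Let $(1,k)\in F_J$. It acts trivially on $V_J$, so it lies in $F_\emptyset$. It
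therefore normalizes every $\Gamma_{J'}$, and it centralizes them because they
are graphs over subalgebras of $\fg$. So it is central in $F$. As it fixes the
chamber, it acts trivially on $N$, that is, $k=1$. Thus $F_J\to H_J$ is an
isomorphism.

Consequently $F$ acts freely on $G\times N$ by $(h,k)(g,n)=(gh^{-1},kn)$. The
group $G\times F$ acts hyperpolarly on the symmetric space $G\times N$. The
induced action of $G$ on $(G\times N)/F$ has chamber $C_0$, isotropy groups
$H_J$ and slice representations $\rho_J$. By 2.1 it is equivariantly
diffeomorphic to the action on $M$. The quotient metric is nonnegatively curved
by O'Neill's formula.\qed

\section{Exotic actions of cohomogeneity two}
In this section we realize the rows of Table 1, and then describe the mean
curvature flow in $M_{a,b}$. The first row is realized by $M_{a,b}$. For the
others it suffices, by 2.1, to give the groups $H_J\subset G$ and the slices.
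The resulting manifold has finite fundamental group: either $G$ is semisimple,
or its central circle is the image of a circle in $H_1$. We pass to the
universal cover, on which a finite cover of $G$ acts.

\head{4.1. The cases $(2,2,3)$, $(3,2,3)$ and $(1,1,5)$}
Let $A$ be a group with a representation $V_{01}$ from Table 2, and let
$A_\emptyset,A_0,A_1$ be its isotropy groups along a chamber. Let
$\psi:A\to R$ be a homomorphism. Let
$R_\emptyset\subset R_2\subset R_{12}\subset R$ be subgroups normalized by
$\psi(A)$, $\psi(A_0)$ and $\psi(A_1)$ respectively. Write $\Delta$ for graphs
of $\psi$ in $G=A\times R$, and put
$$H_{01}=\Delta(A)R_\emptyset,\qquad H_{02}=\Delta(A_0)R_2,\qquad
H_{12}=\Delta(A_1)R_{12},$$
$$H_0=\Delta(A_0)R_\emptyset,\qquad H_1=\Delta(A_1)R_\emptyset,\qquad
H_2=\Delta(A_\emptyset)R_2,\qquad H=\Delta(A_\emptyset)R_\emptyset.$$
In our examples $R_{12}$ is $SU(3)$ acting on $W=\C^3$, or $G_2$ acting on
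$W=\R^7$. The groups $R_2$ and $R_\emptyset$ are the pointwise stabilizers in
$R_{12}$ of a line $\ell$ and of a plane $\Pi\supset\ell$. The choices are as
follows.

\smallskip
$(2,2,3)$: Let $A=Sp(2)\subset R=SU(4)$, with its adjoint representation. Take
$$A_\emptyset=\{{\rm diag}(s,t,\bar t,\bar s)\},\quad
A_1=\{{\rm diag}(s,g,\bar s)\,\vert\,g\in SU(2)\},\quad
A_0=A\cap(U(2)\times U(2)),$$
and $W=\langle e_2,e_3,e_4\rangle$, $\Pi=\langle e_2,e_3\rangle$,
$\ell=\langle e_2\rangle$.

$(3,2,3)$: Let $A=SU(2)\times SU(3)$ act on ${\rm Hom}(\Pi,\C^3)$, where
$\Pi=\langle e_1,e_2\rangle$ and $\ell=\langle e_1\rangle$. Let $\psi$ be the
projection to $R=SU(3)$.

$(1,1,5)$: Let $\Pi=\langle{\bf i},{\bf j}\rangle$ and
$\ell=\langle{\bf i}\rangle$. Let $A=\{e^{t{\bf k}}\}\times Sp(1)$ act on
${\rm Hom}(\Pi,{\rm Im}\,\HH)$ by $(s,q)T=\Ad(q)\,T\,\Ad(s)^{-1}$. Define $\psi$
on $\R^7={\rm Im}\,\HH\oplus\HH$ by
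$$\psi(s,q)(u,v)=(qu\bar q,v\bar s),\ \ R=SO(7),\qquad\mbox{or}\qquad
\psi(s,q)(u,v)=(qu\bar q,v\bar q),\ \ R=G_2.$$

\smallskip
In the last two cases $A_1$ is the stabilizer of the inclusion of $\Pi$, and
$A_0$ is the stabilizer of the orthogonal projection of $\Pi$ onto $\ell$. For
$(1,1,5)$ this gives $A_1=\{q=\pm s\}$,
$A_\emptyset=\{q=\pm s,\ s^4=1\}$ and
$A_0=A_\emptyset\cdot\{(1,e^{t{\bf i}})\}$. So $\psi(A_1)\subset G_2$, and
$\psi(A_0)$ normalizes $SU(3)$.

In every case $\psi(A_1)$ preserves $W$ and $\Pi$, it is transitive on the
lines in $\Pi$, and $A_\emptyset$ is the stabilizer of $\ell$ in $A_1$. Let
$H_{01}$ act on $V_{01}$ through $A$. Let $H_{12}$ act on
$V_{12}={\rm Hom}(\Pi,W)$ by $(a,g)T=gT\psi(a)^{-1}$. The stabilizers of the
inclusion and of the projection onto $\ell$ are then $H_1$ and $H_2$.

The group $H_{02}$ is transitive on the product of spheres
$(A_0/A_\emptyset)\times(R_2/R_\emptyset)$. On the second sphere $R_2$ acts by
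left translations and $\Delta(A_0)$ by conjugation. This action is linear. That
is clear for $S^3=SU(2)$. For $S^5=SU(3)/SU(2)$, each conjugation is induced by
a unitary or antiunitary map preserving the complex line of the base point, and
we can multiply this map by a scalar so that it fixes the base point. So we
obtain the slice $V_0\oplus V_2$, with stabilizers $H_0$ and $H_2$.

For $(2,2,3)$ and $(3,2,3)$, the ideal $\su(2)$ of $\fh_{02}$ which centralizes
$R_2$ acts on both summands. So we are in case (a). For $(1,1,5)$, the element
$X_0$ generates $(1,e^{t{\bf i}/2})$. Under the two choices of $\psi$ it acts on
$\C^3={\bf i}^\perp$ with weights $\pm(1,0,0)$ and
$\pm(1,-\frac12,-\frac12)$. Its weights on $\su(3)\ominus\fu(2)$ are therefore
$\pm1$ and $\pm\frac32$. So we are in case (c), with $c=2$ and $c=3$
respectively.

\head{4.2. The case $(1,5,4)$}
Let $G=SO(11)$ act on ${\rm Im}\,\HH\oplus\HH\oplus\HH$. Let $G_2$ act on the
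first two summands, and let $Sp(2)\supset Sp(1)'\times Sp(1)''$ act from the
left on the last two. Let $T$ be the circle of the maps
$$(u,v,w)\mapsto(su\bar s,v\bar s,w\bar s),\qquad s=e^{t{\bf k}},$$
and let $\Lambda\subset T$ be given by $s^4=1$. Extend the complex structure of
$SU(3)\subset G_2$ to ${\bf i}^\perp=\R^{10}$ by using the same right
multiplication on both copies of $\HH$. This defines a subgroup $SU(5)$. It
contains $Sp(2)$ and $SU(3)\times Sp(1)''$, and it is normalized by $\Lambda$.
Put
$$H_{01}=T\cdot(G_2\times Sp(1)''),\qquad H_{02}=T\cdot Sp(2),\qquad
H_{12}=\Lambda\cdot SU(5),$$
$$H_0=T\cdot(Sp(1)'\times Sp(1)''),\quad
H_1=\Lambda\cdot(SU(3)\times Sp(1)''),\quad H_2=\Lambda\cdot Sp(2),$$
and $H=\Lambda\cdot(Sp(1)'\times Sp(1)'')$.

The group $H_{01}$ acts on ${\rm Hom}(\Pi,\R^7)$, where
$\Pi=\langle{\bf i},{\bf j}\rangle$. It acts on $\Pi$ through $\Ad(s)$, and on
$\R^7$ by restriction. The stabilizers of the inclusion and of the projection
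onto $\R{\bf i}$ are $H_0$ and $H_1$.

The group $H_{02}$ acts on $\C\oplus\R^5$ through $s^4$ and
$Sp(2)\to SO(5)$, with stabilizers $H_0$ and $H_2$.

The group $H_{12}$ acts on $\so(10)\ominus\fu(5)\cong\Lambda^2\C^5$. A chamber
consists of the maps $(u,v,w)\mapsto(0,\lambda v{\bf k},\mu w{\bf k})$ with
$0\leq\lambda\leq\mu$, and the stabilizers of its two walls are $H_1$ and
$H_2$. The multiplicities are $(1,5,4)$. This completes the proof of Theorem B
(iii).

\head{4.3. The mean curvature flow in $M_{a,b}$}
Give $M_{a,b}$ the metric induced by the sphere. Let $\lambda_1,\lambda_2$ and
$\mu_1,\mu_2$ be the diagonal entries of $A$ and $B$ in (3.4). The Killing
fields which move the lower rows, or the imaginary parts of the diagonals,
contribute the factor $(\lambda_1\lambda_2)^{4a-5}(\mu_1\mu_2)^{4b-5}$ to the
volume of the orbit. The off-diagonal parts of the three copies of $\spp(2)$
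give four Gram blocks
$$\begin{pmatrix}
\lambda_1^2+\lambda_2^2&0&-2\lambda_1\lambda_2\\
0&\mu_1^2+\mu_2^2&-2\mu_1\mu_2\\
-2\lambda_1\lambda_2&-2\mu_1\mu_2&1
\end{pmatrix},$$
each of determinant $(\lambda_1^2-\lambda_2^2)^2$. So the mean curvature vector
field of the principal orbits is the gradient of the convex function
$$-(4a-5)\log(\cos\theta_1\cos\theta_2)-(4b-5)\log(\sin\theta_1\sin\theta_2)
-4\log\left(\sin(\theta_2-\theta_1)\sin(\theta_2+\theta_1)\right).$$
Put $x_1=\theta_1$ and $x_2=\frac\pi2-\theta_2$. Up to a constant factor, this
gradient is the vector field of [Koi, Table 3] for the Hermann action of
$Sp(a)\times Sp(b)$ on the Grassmannian of planes in $\HH^{a+b}$. Hence the
principal orbits in $M_{a,b}$ collapse exactly as described in Fact 1, although
the action does not come from a symmetric space.

\vspace{0.7truecm}
\centerline{{\bf References}}
\vspace{0.3truecm}

{\small\parindent=0pt\parskip=3pt
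[AR] M. M. Alexandrino and M. Radeschi, Mean curvature flow of singular
Riemannian foliations, J. Geom. Anal. {\bf 26} (2016) 2204-2220.

[AT] M. M. Alexandrino and D. T\"oben, Singular Riemannian foliations on simply
connected spaces, Differential Geom. Appl. {\bf 24} (2006) 383-397.

[B] S. Berman, On generators and relations for certain involutory subalgebras
of Kac-Moody Lie algebras, Comm. Algebra {\bf 17} (1989) 3165-3185.

[Che] J. Cheeger, Some examples of manifolds of nonnegative curvature,
J. Differential Geom. {\bf 8} (1973) 623-628.

[Chr] U. Christ, Homogeneity of equifocal submanifolds, J. Differential Geom.
{\bf 62} (2002) 1-15.

[D] J. Dadok, Polar coordinates induced by actions of compact Lie groups,
Trans. Amer. Math. Soc. {\bf 288} (1985) 125-137.

[EH] J.-H. Eschenburg and E. Heintze, On the classification of polar
representations, Math. Z. {\bf 232} (1999) 391-398.

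[FG] F. Fang and K. Grove, Reflection groups in non-negative curvature,
J. Differential Geom. {\bf 102} (2016) 179-205.

[FGT] F. Fang, K. Grove and G. Thorbergsson, Tits geometry and positive
curvature, Acta Math. {\bf 218} (2017) 1-53.

[FKM] D. Ferus, H. Karcher and H. F. M\"unzner, Cliffordalgebren und neue
isoparametrische Hyperfl\"achen, Math. Z. {\bf 177} (1981) 479-502.

[GWZ] K. Grove, B. Wilking and W. Ziller, Positively curved cohomogeneity one
manifolds and 3-Sasakian geometry, J. Differential Geom. {\bf 78} (2008)
33-111.

[GZ] K. Grove and W. Ziller, Polar manifolds and actions, J. Fixed Point Theory
Appl. {\bf 11} (2012) 279-313.

[HPTT] E. Heintze, R. S. Palais, C. L. Terng and G. Thorbergsson, Hyperpolar
actions on symmetric spaces, in: Geometry, topology and physics for Raoul Bott,
International Press, 1995, 214-245.

[Ka] V. G. Kac, Infinite dimensional Lie algebras, third edition, Cambridge
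University Press, 1990.

[Koi] N. Koike, Collapse of the mean curvature flow for equifocal submanifolds,
Asian J. Math. {\bf 15} (2011) 101-128.

[Kol1] A. Kollross, A classification of hyperpolar and cohomogeneity one
actions, Trans. Amer. Math. Soc. {\bf 354} (2002) 571-612.

[Kol2] A. Kollross, Hyperpolar actions on reducible symmetric spaces,
Transform. Groups {\bf 22} (2017) 207-228.

[KL] L. Kramer and A. Lytchak, Homogeneous compact geometries, Transform.
Groups {\bf 19} (2014) 793-852, and erratum in the same journal.

[LR] X. Liu and M. Radeschi, Polar foliations on symmetric spaces and mean
curvature flow, J. Reine Angew. Math. {\bf 791} (2022) 135-155.

[Me] R. A. E. Mendes, Extending tensors on polar manifolds, Math. Ann.
{\bf 365} (2016) 1409-1424.

[NSS] E. Neher, A. Savage and P. Senesi, Irreducible finite-dimensional
representations of equivariant map algebras, Trans. Amer. Math. Soc. {\bf 364}
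(2012) 2619-2646.

[QTY] C. Qian, Z. Tang and W. Yan, Clifford systems, harmonic maps and metrics
with non-negative curvature, arXiv:2202.09078.

[T] C. L. Terng, Polar actions on Hilbert space, J. Geom. Anal. {\bf 5} (1995)
129-150.

[TT] C. L. Terng and G. Thorbergsson, Submanifold geometry in symmetric spaces,
J. Differential Geom. {\bf 42} (1995) 665-718.
\par}

\end{document}
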